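\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\wt}{\widetilde}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\rank}{rank}
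\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title{Lim Cohen-Macaulay sequences in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every three-dimensional complete local domain of mixed characteristic with F-finite residue field has a lim Cohen-Macaulay sequence of modules. By examples of Anghel and Chindea, three is the largest dimension in which this can hold. We also show that even weakly lim Cohen-Macaulay sequences can fail to exist, in dimension three in equal characteristic zero and in dimension four in mixed characteristic. In contrast, they exist in every dimension for domains of mixed characteristic that become regular when $p$ is inverted.
\end{abstract}

\maketitle

\section{Introduction}

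In this paper local rings are commutative and Noetherian, and $p$ is a prime. The coefficient rings built in \S\ref{matrices} are not commutative, and modules over them are right modules. The results are stated in \S\ref{summary}. We fix conventions in \S\ref{terms} and discuss earlier work in \S\ref{earlier}.

\subsection{Executive summary}\label{summary}
Bhatt, Hochster and Ma \cite{BHM} proposed the following asymptotic replacement for a small Cohen-Macaulay module.

\begin{definition}
Let $R$ be local of dimension $d$ with system of parameters $\underline x$, and let $M_n$ be finitely generated modules of dimension $d$. Write $h_i$ for the length of Koszul homology and $\nu$ for the least number of generators. The sequence $\{M_n\}$ is \emph{lim Cohen-Macaulay} if $h_i(\underline x;M_n)=o(\nu(M_n))$ for all $i\ge1$. It is \emph{weakly lim Cohen-Macaulay} if $\sum_{i\geq 1}(-1)^{i-1}h_i(\underline x;M_n)=o(\nu(M_n))$.
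\end{definition}

Lim Cohen-Macaulay sequences exist over F-finite local rings of characteristic $p$ \cite[Theorem 5.4]{BHM}, and they were conjectured to exist in mixed characteristic \cite{Ho17}. Anghel and Chindea \cite{AC26} have since given counterexamples, in every dimension $\ge3$ in equal characteristic zero and in every dimension $\ge4$ in mixed characteristic. This leaves dimension three in mixed characteristic. It also leaves the weak form of the conjecture \cite[Conjectures 10.1 and 13.1]{Ho17}, which \cite{AC26} records as open. We settle both questions.

\begin{theorem*}[\ref{main}]
Every complete local domain of mixed characteristic and dimension at most three with F-finite residue field has a lim Cohen-Macaulay sequence.
\end{theorem*}

\begin{theorem*}[\ref{noweak}]
There are complete normal local domains with no weakly lim Cohen-Macaulay sequence, in every dimension $\ge3$ with residue field $\mathbb C$, and in every dimension $\ge4$ in mixed characteristic with residue field $\overline{\mathbb F}_p$.
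\end{theorem*}

In dimension at most two the normalization is Cohen-Macaulay. The two theorems and \cite[Theorem 5.4]{BHM} therefore determine the exact range in which the existence conjecture holds.

\begin{corollary}
Consider the complete local domains with algebraically closed residue field of a given dimension $d$ and a given characteristic. All of them have lim Cohen-Macaulay sequences if and only if all of them have weakly lim Cohen-Macaulay sequences. This happens for every $d$ in characteristic $p$, exactly for $d\le3$ in mixed characteristic, and exactly for $d\le2$ in equal characteristic zero.
\end{corollary}

Our counterexamples in mixed characteristic come from singular points of the generic fiber. For the weak condition, such points are necessary.

\begin{theorem*}[\ref{regular}]
Let $R$ be a complete local domain of mixed characteristic, of any dimension, with F-finite residue field. If $R[1/p]$ is regular, then $R$ has a weakly lim Cohen-Macaulay sequence.
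\end{theorem*}

We do not know whether ``weakly'' can be removed from this last statement when $d\geq4$. By \cite[\S3]{HS26}, Theorem~\ref{main} also gives the Q-sequence conjecture in dimension three.

In \S\ref{upgrade} we show that the weak and ordinary conditions are equivalent, as far as existence goes, for three-dimensional Galois extensions of regular rings. We deduce Theorem~\ref{noweak}. In \S\ref{matrices} we interpret a weakly lim Cohen-Macaulay sequence as a matrix representation of $R$ over a ring $\Lambda$ of matrices modulo small rank. In \S\ref{purity} almost purity supplies a representation over the $p$-adic completion $\hL$.

What remains is to lift this representation from $\hL$ to $\Lambda$, and that is a problem on the generic fiber. In \S\ref{sheaves} and \S\ref{three} we solve it when the generic fiber is a surface, using an equivariant resolution and a tilting bundle. In \S\ref{generic} we solve it when the generic fiber is regular.

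\subsection{Terminology and notation}\label{terms}
For a finitely generated module over a regular local ring $D$, put $\df(M)=\nu_D(M)-\rank_D(M)$. Let $R$ be a local domain that is a module-finite extension of $D$. By \cite[\S4]{BHM}, a sequence of $R$-modules of positive rank is weakly lim Cohen-Macaulay if and only if $\df(M_n)=o(\nu_D(M_n))$. It is lim Cohen-Macaulay if and only if the higher Betti numbers over $D$ are $o(\nu_D(M_n))$. Both conditions survive restriction of scalars from a module-finite local extension. The weak condition survives killing torsion.

A \emph{Galois extension} of a complete regular local ring is its normalization in a finite Galois extension of its fraction field. A subscript $\Q$ means $\otimes\,\Q$. A perfect complex has \emph{amplitude} $\le a$ if it is represented by a bounded complex of finitely generated projectives that vanishes in homological degrees $>a$.

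\subsection{Earlier work}\label{earlier}
The small Cohen-Macaulay conjecture has recently been disproved in characteristic zero \cite{Ch26,OAIb}. The examples of \cite{AC26} build on that work, and they are an input to Theorem~\ref{noweak}. In mixed characteristic, lim Cohen-Macaulay sequences were known for special rings, such as those with a Frobenius lift \cite[\S11]{BHM} or a perfectoid tower \cite{IS25}.

Serre's positivity conjecture, the original motivation in \cite{BHM}, was proved by OpenAI \cite{OAIa}; see also \cite{Ma26}. Those proofs use infinitely generated perfectoid algebras and normalized length, as developed in \cite{CLMST}, rather than sequences of finitely generated modules. We borrow from these papers the use of the perfectoidization of a Noether normalization, and the principle that almost zero objects have negligible size. The rational $K$-theoretic descent along a Galois cover in \S\ref{generic} follows an idea of \cite{OAIa}, which also works with a noncommutative ring of asymptotic objects. Ultraproducts of matrix rings modulo small rank occur in \cite{ES04}. The construction of tilting bundles by universal extensions is from \cite{HP14}. Lemma~\ref{nagata} is a variant of a classical argument of Nagata.

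\section{The weak condition in dimension three}\label{upgrade}

In the next two results $D$ is a complete regular local ring of dimension three, of any characteristic. Generators and ranks are counted over $D$.

\begin{lemma}\label{lowdim}
Let $\delta,x,y$ be a system of parameters of $D$, and let $Q$ be a finitely generated module killed by $\delta$. Its largest submodule $Q^0$ of dimension $\le1$ satisfies $\nu(Q^0)\le h_1(x,y;Q)$.
\end{lemma}

\begin{proof}
Put $Q'=Q/Q^0$ and take Koszul homology on $x,y$. Then $h_2(Q')=0$ and $\chi(Q')=\chi(Q)$. The long exact sequence gives
\[\nu(Q^0)\le h_0(Q^0)\le h_1(Q')+h_0(Q)-h_0(Q')=h_0(Q)-\chi(Q)\le h_1(Q).\qedhere\]
\end{proof}

\begin{theorem}\label{weakstrong}
If a Galois extension $R$ of $D$ has a weakly lim Cohen-Macaulay sequence, then it has a lim Cohen-Macaulay sequence.
\end{theorem}

\begin{proof}
Let $G$ be the Galois group. Generically $R\otimes_DR$ is a product of fields indexed by $G$. Multiply the primitive idempotents by a suitable nonzero element of $D$. This gives elements $\epsilon_\sigma\in R\otimes_DR$, for $\sigma\in G$, with $(a\otimes1)\epsilon_\sigma=(1\otimes\sigma a)\epsilon_\sigma$ for all $a\in R$. The quotient $C$ of $R\otimes_DR$ by these elements is killed by a nonzero $\delta\in\m_D$. For an $R$-module $H$, the module $C\otimes_RH$ is the quotient of $R\otimes_DH$ by the images of $|G|$ $D$-linear maps from $H$. We regard it as an $R$-module through the left factor. Extend $\delta$ to a system of parameters $\delta,x,y$.

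Let $M$ run through a weakly lim Cohen-Macaulay sequence of torsion-free modules. Put $N=\nu(M)$ and choose a surjection $F=D^N\to M$. Let $\overline M$ be $M/\delta^2M$ modulo its largest submodule of dimension $\le1$. Since $\overline M$ has positive depth, the kernel $\Omega$ of $F/\delta^2F\to\overline M$ is zero or Cohen-Macaulay of dimension two. Hence
\[\nu(\Omega)\le e(x,y;\Omega)=\df(M)\,\ell\bigl(D/(\delta^2,x,y)\bigr)=o(N).\]

Put $Q=C\otimes_R\overline M$ and $M'=\ker(R\otimes_DF\to Q)$. The $R$-module $M'$ has rank $|G|N$. It is generated by $\delta^2(R\otimes F)$, by lifts of generators of $R\otimes\Omega$, and by $|G|N$ further elements. Since $\delta(R\otimes F)\subseteq M'$, Nakayama's lemma lets us omit $\delta^2(R\otimes F)$. Thus $\df(M')=o(N)$.

The sequence $x,y$ is regular on the normal ring $R$. So $H_1(x,y;Q)$ embeds in $H=M'/(x,y)M'$, and its image is killed by $\delta$. At each minimal prime $\mathfrak p$ of $(x,y)$ we have $\ell(H_{\mathfrak p})\ge\rank(M')\,\ell(D_{\mathfrak p}/(x,y))$. Therefore
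\[h_1(x,y;Q)\le\ell(0:_H\delta)=\ell(H/\delta H)-e(\delta;H)\le\df(M')\,\ell\bigl(D/(\delta,x,y)\bigr)=o(N).\]
By Lemma~\ref{lowdim}, $M''=\ker(R\otimes F\to Q/Q^0)$ is obtained from $M'$ by adding $o(N)$ generators, so $\df(M'')=o(N)$. Now $R\otimes F$ has depth $\ge2$ and $Q/Q^0$ has depth $\ge1$. Hence $M''$ has projective dimension $\le1$ over $D$, and its only higher Betti number is $\df(M'')$. The modules $M''$ form the required sequence.
\end{proof}

We use the following result of \cite[Theorem 1.3 and the examples following it]{AC26}. There is a smooth projective surface with an ample divisor, defined over a number field, whose section ring over $\mathbb C$, completed at the vertex, has no lim Cohen-Macaulay sequence. One may take a blown-up Hirzebruch-Kummer cover attached to the Hesse arrangement. Call this three-dimensional normal domain $S$.

\begin{theorem}\label{noweak}
There are complete normal local domains with no weakly lim Cohen-Macaulay sequence, in every dimension $\ge3$ with residue field $\mathbb C$, and in every dimension $\ge4$ in mixed characteristic with residue field $\overline{\mathbb F}_p$.
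\end{theorem}

\begin{proof}
Choose a Noether normalization $D\subseteq S$ and a Galois extension $R$ of $D$ containing $S$. By Theorem~\ref{weakstrong} and restriction of scalars, $R$ has no weakly lim Cohen-Macaulay sequence.

For mixed characteristic we use an integral model, as in \cite{AC26}. Let $\kappa$ be a finite extension of $W(\overline{\mathbb F}_p)_\Q$ containing the field of definition. Choose a finitely generated normal graded $\cO_\kappa$-algebra whose generic fiber is the section ring over $\kappa$. Let $R_0$ be its completion at the homogeneous maximal ideal. It is a normal domain of dimension four.

The elements of positive degree generate a prime $\mathfrak p$ of height three, and the completion $S_0$ of $(R_0)_{\mathfrak p}$ is the completed section ring over $\kappa$. An embedding $\kappa\to\mathbb C$ over the number field gives a flat local map $S_0\to S$ whose closed fiber is a field. By \cite[Proposition 4.12]{BHM}, $S_0$ has no lim Cohen-Macaulay sequence.

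Let $R\supseteq R_0$ be a Galois extension of a Noether-Cohen normalization $D$ of $R_0$, and put $\mathfrak q=\mathfrak p\cap D$. Then $R\otimes_D\widehat{D_{\mathfrak q}}$ is a product of Galois extensions of $\widehat{D_{\mathfrak q}}$. One of them, $R_1$, is a module-finite extension of $S_0$. Suppose that $\{M_n\}$ is weakly lim Cohen-Macaulay over $R$. Base change to $\widehat{D_{\mathfrak q}}$ preserves rank and does not increase $\df$. Moreover $\df$ is additive on direct sums and nonnegative, and the $R_1$-component carries a fixed positive fraction of the rank. So these components form a weakly lim Cohen-Macaulay sequence over $R_1$. Theorem~\ref{weakstrong} then gives a lim Cohen-Macaulay sequence over $S_0$, a contradiction.

To raise the dimension, adjoin power series variables. Passing from a module $M$ over $D[[t]]$ to $M/tM$ over $D$ preserves $\nu$ and does not lower the rank. Hence a weakly lim Cohen-Macaulay sequence over $R[[t]]$ would give one over $R$.
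\end{proof}

\section{Matrices modulo small rank}\label{matrices}

\begin{notation}
From now on $k$ is an F-finite field of characteristic $p$, $V$ is its Cohen ring, and $A=V[[x_1,\dots,x_{d-1}]]$. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Given positive integers $r_n$, put
\[\Pi=\prod_nM_{r_n}(A),\qquad \Lambda=\Pi\Big/\Bigl\{(a_n):\lim_\omega\frac{\rank a_n}{r_n}=0\Bigr\},\qquad \hL=\varprojlim_j\Lambda/p^j\Lambda .\]
An idempotent of $M_m(\Lambda)$ is \emph{standard} if it is represented by diagonal matrices with entries $0$ and $1$.
\end{notation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The Jacobson radicals of $\Lambda$ and $\hL$ contain $\m_A$, and both rings are $p$-torsion-free.
\item[(b)] The maps $\Lambda\to\hL$ and $\Lambda_\Q\to\hL_\Q$ are surjective with the same kernel $\fj$. It lies in the Jacobson radical of $\Lambda_\Q$.
\item[(c)] The derivations $\partial/\partial x_i$ extend to commuting derivations of $\hL$.
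\item[(d)] If $d=3$, then $\Lambda$ and $\hL$ are flat over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\Pi$ is $p$-adically complete and $\m_A$ lies in its radical. So $\Pi\to\hL$ is surjective, and $\m_A$ lies in the radicals of $\Lambda$ and $\hL$. Nonzero scalars preserve rank, so $\Lambda$ is torsion-free. Hence $\fj=\bigcap p^j\Lambda$ satisfies $p\fj=\fj$. As $1+\fj$ consists of units, (a) and (b) follow. For (c), differentiate entrywise. Factoring $a$ over the fraction field shows that $\rank\partial a\le2\rank a$.

For (d), it suffices to show that every system of parameters $f_1,f_2,f_3$ is a regular sequence on $\Lambda$ \cite[6.7]{HH92}. Flatness of $\hL$ then follows from \cite[Tag 0912]{St}. We know that $f_1$ is a nonzerodivisor.

Let $i\in\{1,2\}$ and $\overline A=A/(f_1,\dots,f_i)$. For $a\in\Pi$, let $\mu_n$ be the multiplicity, with respect to the remaining parameters, of the image of $a_n$ in $\overline A^{\,r_n}$. We claim that $a$ maps into $(f_1,\dots,f_i)\Lambda$ if and only if $\lim_\omega\mu_n/r_n=0$.

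For a minimal prime $\mathfrak p$ of $\overline A$, the cokernel of $a_n$ over $\overline A_{\mathfrak p}$ has length at least $(r_n-\rank a_n)\ell(\overline A_{\mathfrak p})$. So $\mu_n\le\rank(a_n)\,\ell(A/(f_1,f_2,f_3))$, which proves ``only if''. Conversely, enlarge the image of $a_n$ to the largest submodule of $\overline A^{\,r_n}$ that agrees with it at the minimal primes. Since $\dim\overline A\le2$, this submodule is Cohen-Macaulay, so it has at most $\mu_n$ generators. Thus $a_n$ is congruent to a matrix of rank $\le\mu_n$, and the claim follows. Multiplying $a$ by $f_{i+1}$ does not change $\mu_n$, so $f_{i+1}$ is a nonzerodivisor on $\Lambda/(f_1,\dots,f_i)$.
\end{proof}

\begin{proposition}\label{criterion}
Let $R$ be a module-finite extension domain of $A$. Let $\rho:R\to M_r(\hL)$ be an $A$-algebra map, with $r\ge1$, and let $P=\hL^r$ with $R$ acting through $\rho$. Suppose there is a complex $M$ of $R\otimes_A\Lambda_\Q$-modules, perfect over $\Lambda_\Q$, such that $M\otimes^L_{\Lambda_\Q}\hL_\Q\simeq P_\Q$ compatibly with the action of $R$. Then $R$ has a weakly lim Cohen-Macaulay sequence.
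\end{proposition}

\begin{proof}
Apply Nakayama's lemma to the lowest homology of $M$, which is finitely generated. We see that $M$ has no negative homology and that $H_0(M)/H_0(M)\fj=P_\Q$. Lifting the basis gives a map $\Lambda_\Q^r\to M$. Its cone is perfect with zero reduction, hence is zero. So $\rho$ lifts to an $A$-algebra map $R\to M_r(\Lambda_\Q)$. This map lands in $M_r(\Lambda)$, because $\fj\subseteq\Lambda$.

Choose $A$-module generators $c_1=1,c_2,\dots,c_s$ of $R$. Represent their images by endomorphisms $\varphi_{i,n}$ of $F_n=A^{rr_n}$. The algebra $R$ is defined by finitely many relations: $c_1=1$, the linear relations, and the multiplication table. Evaluate these at the $\varphi_{i,n}$, and let $U_n\subseteq F_n\otimes\operatorname{Frac}A$ be the span of the images of the resulting matrices. Then $\lim_\omega\dim U_n/r_n=0$.

By the multiplication table, $U_n'=U_n+\sum_i\varphi_{i,n}U_n$ is stable under every $\varphi_{i,n}$. So the image $M_n$ of $F_n$ modulo $U_n'$ is an $R$-module. It has $\nu_A(M_n)\le rr_n$ and $\rank_AM_n\ge rr_n-(s+1)\dim U_n$. A subsequence of $\{M_n\}$ is weakly lim Cohen-Macaulay.
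\end{proof}

\begin{lemma}\label{standard}
In each of the following cases, $P\cong C\otimes_Ae\hL^m$ for some standard idempotent $e$.
\begin{enumerate}
\item[(a)] $d=3$, $C$ is a regular module-finite local extension of $A$ with residue field $k$, and $P$ is a $C\otimes_A\hL$-module that is finite free over $\hL$.
\item[(b)] $C$ is an $A$-algebra that is a finite field extension of $V_\Q$, and $P$ is a finitely generated projective $C\otimes_A\hL$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The module $P$ is finitely presented over $C\otimes\hL$, being the cokernel of a map $C\otimes C\otimes P\to C\otimes P$. The ring $(C\otimes\hL)/\m_C$ is a quotient of $\prod M_{r_n}(k)$, so every matrix over it is equivalent to a diagonal matrix of zeros and ones. By Nakayama's lemma there is a surjection $C\otimes e\hL^m\to P$ that is bijective modulo $\m_C$. Its kernel is finitely generated. Since $P$ is flat over $A$, it has depth three, so $\Tor_1^C(P,k)=0$. The kernel therefore vanishes modulo $\m_C$, and hence is zero.

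(b) Let $O$ be the ring of integers of $C$, with uniformizer $\pi$. It is a finite $A$-algebra, and $O\otimes_A\hL$ is a quotient of $\prod M_{r_n}(O)$. Let $P$ be the image of an idempotent matrix $\epsilon$. Smith normal form gives $\pi^c\epsilon=U\Delta U'$ for some $c$, where $U,U'$ are invertible over $O\otimes\hL$ and $\Delta$ is represented by diagonal matrices over $O$. Then $\Delta U'U\Delta=\pi^c\Delta$.

Let $e$ select the diagonal entries of valuation $\le c$, and write $(1-e)\Delta=\pi^{c+1}\Delta'$. Multiplying the last identity by $1-e$ on both sides gives $\Delta'(1-\pi U'U\Delta')=0$ over $C\otimes\hL$. The second factor is a unit, so $\Delta'=0$. Thus $\Delta$ and $e$ have the same image over $C\otimes\hL$.
\end{proof}

\section{Representations from almost purity}\label{purity}

We need the almost purity theorem in the following form.

\begin{theorem}[{\cite[\S10.1, Theorems 10.9 and 10.11]{BS22}}]\label{BS}
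Let $A_\infty$ be a perfectoid ring, $g\in A_\infty$, and $J=\ker(A_\infty\to(A_\infty/g)_{\rm perfd})$. Then $J=J^2+pJ$. Let $S$ be a finite, finitely presented $A_\infty$-algebra with an action of a finite group $G$, such that $S[1/g]$ is a $G$-Galois cover of $A_\infty[1/g]$. Then there is a universal perfectoid $S$-algebra $B$. The ideal $J$ kills the cohomology of the cones of $A_\infty\to\RG(G,B)$ and of $B\widehat\otimes^L_{A_\infty}B\to\prod_GB$.
\end{theorem}

\begin{proposition}\label{rep}
Let $R$ be a module-finite extension domain of $A$. For suitable $(r_n)$ and $r\ge1$ there is an $A$-algebra map $\rho:R\to M_r(\hL)$. If $d=3$ and $I=(x_1,x_2)A$, we can also find standard idempotents $e_0,e_1$ with $e_0+e_1=1$ such that
\begin{equation}\label{filt}
e_t\,\rho(a)\,e_s\in I^{j+s-t}M_r(\hL)\qquad\text{for all }j\ge0,\ a\in\overline{I^jR},\ s,t\in\{0,1\}.
\end{equation}
Here the bar denotes integral closure, and $I^{-1}=A$.
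\end{proposition}

\begin{proof}
We may enlarge $R$ to a Galois extension of $A$, with group $G$ of order $r$.

\emph{Step 1: the tower.} Let $t_1,\dots,t_l\in V$ lift a $p$-basis of $k$. Obtain $A_m$ from $A$ by adjoining compatible $p^m$-th roots of $p$, of the $t_i$, and of the $x_i$. The $p$-adic completion $A_\infty$ of $\bigcup A_m$ is perfectoid. Its elements have unique $p$-adically convergent expansions $\sum c_\mu\mu$. Here $c_\mu\in A$, and $\mu$ runs over the monomials in $p$, the $t_i$ and the $x_i$ with exponents in $\mathbb Z[1/p]\cap[0,1)$. The monomials lying in $A_m$ form a basis of $A_m$.

For $0<\lambda\le1$, let $v_\lambda$ be the monomial valuation with $v_\lambda(p)=\lambda$ and $v_\lambda(x_i)=1$. It extends by continuity to $A_\infty$, where $v_\lambda(\sum c_\mu\mu)=\min v_\lambda(c_\mu\mu)$. Let $\Omega_\lambda$ be a complete algebraically closed valued field extending $(A_\infty,v_\lambda)$.

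Apply Theorem~\ref{BS} to $S=R\otimes_AA_\infty$, with a nonzero $g\in A$ such that $R[1/g]$ is \'etale over $A$. The valuation ring of $\Omega_\lambda$ is perfectoid and receives a map from $S$. So it receives an $A_\infty$-algebra map from $B$. In particular $A_\infty\to B$ is injective. The infimum $\gamma$ of $v_1$ on $J$ is finite, since $g\in J$. The identity $J=J^2+pJ$ gives $\gamma\ge\min(2\gamma,\gamma+1)$, so $\gamma=0$.

\emph{Step 2: representations with small denominators.} Fix $n\geq 1$, and choose $h\in J$ with $v_1(h)<1/(2rn)$. By Theorem~\ref{BS}, $\tau(b)=h\sum_\sigma\sigma(b)$ lies in $A_\infty$ for all $b\in B$. By the same theorem, there are finitely many $b_i,b_i'\in B$ such that $\sum_ib_i\sigma(b_i')$ is congruent modulo $p$ to $h$ if $\sigma=1$, and to $0$ otherwise.

Map to $\Omega_1$. The matrices $X=(\sigma b_i)_{\sigma,i}$ and $X'=(\sigma b_i')_{\sigma,i}$ satisfy $X{X'}^{\mathsf T}\equiv h\cdot1$ modulo $p$. By the Cauchy-Binet formula, we may keep just $r$ of the indices $i$ in such a way that the resulting square matrices satisfy $v_1(\det X\det X')\le rv_1(h)$. For $a\in R$ put
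\[\Theta(a)=\bigl(\tau(ab_ib_j')\bigr)_{i,j}\in M_r(A_\infty),\qquad\Delta_n=\det\Theta(1),\qquad\theta_n(a)=\Theta(a)\operatorname{adj}\Theta(1).\]
Over $\Omega_1$ we have $\Theta(a)=hX^{\mathsf T}\operatorname{diag}(\sigma a)X'$. Hence $v_1(\Delta_n)<1/n$. Also $\theta_n$ is $A$-linear, and
\[\theta_n(1)=\Delta_n,\qquad\theta_n(a)\theta_n(a')=\Delta_n\theta_n(aa').\]
If $a\in\overline{I^jR}$, then mapping to $\Omega_\lambda$ shows that the entries of $\theta_n(a)$ have $v_\lambda\ge j$ for every $\lambda$.

\emph{Step 3: passage to $\hL$.} Choose $m=m(n)$ so that all entries of all the $\theta_n(a)$ lie in $A_m+p^nA_\infty$. This is possible since $R$ is a finite $A$-module. Let $r_n=\rank_AA_{m(n)}$. Given a sequence $z_n\in A_{m(n)}+p^nA_\infty$, truncate the expansion of $z_n$ to $A_{m(n)}$ and take its multiplication matrix in the monomial basis. This defines an $A$-algebra map from the ring of such sequences to $\hL$. Let $\Delta$ and $\theta(a)$ be the images of $(\Delta_n)$ and $(\theta_n(a))$.

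With $q=p^m$ we have $A_m/\m_AA_m=k^{1/q}[u_1,\dots,u_d]/(u_1^q,\dots,u_d^q)$. In this ring $\Delta_n$ has an initial monomial $u^\alpha$ with $|\alpha|<q/n$. So the ideal it generates has colength at most $q^d-\prod(q-\alpha_i)\le q^d/n$. Thus the matrix of $\Delta_n$ has corank at most $r_n/n$ modulo $\m_A$. It becomes invertible after adding a matrix of rank at most $r_n/n$. Therefore $\Delta$ is a unit, and $\rho=\Delta^{-1}\theta$ is an $A$-algebra map.

Now let $d=3$. Give a basis monomial $\mu$ the weight $w(\mu)\in\{0,1\}$ equal to the integer part of its total degree in $x_1,x_2$. Let $e_s$ be the projection onto the monomials of weight $s$. For an integer $j\geq 0$, an element $\sum c_\mu\mu$ has $v_\lambda\ge j$ for all $\lambda$ if and only if $c_\mu\in I^{j-w(\mu)}$ for all $\mu$. Hence $\theta$ satisfies \eqref{filt}.

In particular the matrix of $\Delta_n$ is block triangular modulo $I$. Each diagonal block has corank at most $r_n/n$ modulo $\m_A$, so we can make the matrix invertible by small changes in these blocks alone. The inverse is then block triangular modulo $I$ in the same way. So $\rho$ satisfies \eqref{filt}.
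\end{proof}

\section{Sheaves on a resolution of the generic fiber}\label{sheaves}

Throughout this section and the next, $R$ is a Galois extension of $D=V[[u,w]]$ with group $G$. Then $X=\Spec R_\Q$ is an excellent normal surface. The residue fields of its closed points are finite over $V_\Q$.

\begin{discussion}[The resolution]\label{resolution}
By \cite{Lip78}, $X$ has a $G$-equivariant projective resolution $Y\to X$. Choose a $G$-stable reduced divisor $\Sigma$ on $Y$ containing all points with nontrivial inertia group. Blow up orbits of closed points, replacing $\Sigma$ by its reduced preimage, until $\Sigma$ has simple normal crossings. Then blow up its nodes. Now distinct conjugate components of $\Sigma$ are disjoint. Let $\Sigma_1,\dots,\Sigma_t$ be the sums over the orbits of components.

The inertia group of a closed point $y$ acts faithfully on the cotangent space at $y$. It even acts faithfully on the sum of the conormal lines of the $\Sigma_i$ through $y$. This is clear at a node. At a smooth point of $\Sigma$, a nontrivial element acting trivially on the conormal line would fix a curve transversal to $\Sigma$, which is impossible. So the inertia group is abelian, and each of its characters is the fiber of a member of the finite set of equivariant line bundles
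\[\cS=\bigl\{\cO_Y\bigl(\textstyle\sum a_i\Sigma_i\bigr):0\le a_i<|G|\bigr\}.\]

Let $\cN$ be the pullback of a very ample line bundle on $Y/G$. Every equivariant coherent sheaf $\cV$ is a quotient of a finite sum of bundles $L\otimes\cN^{-j}$ with $L\in\cS$, for every $j\gg0$. Indeed, taking invariants is exact in characteristic zero. So one checks on fibers that $\cV$ is generated by the pullbacks from $Y/G$ of the sheaves $(L^{-1}\otimes\cV)^G$, twisted back by $L$.
\end{discussion}

\begin{lemma}\label{param}
There is a system of parameters $p,x_1,x_2$ of $D$ such that the normalized blowup $Y'$ of $(x_1,x_2)$ on $X$ admits an $X$-morphism $f:Y'\to Y$.
\end{lemma}

\begin{proof}
The projective birational map $Y/G\to\Spec D_\Q$ is the blowup of an ideal $\mathfrak c$. Since $D_\Q$ is factorial, we may assume that $V(\mathfrak c)$ is a finite set of closed points $z$. At each $z$ the ideal $\mathfrak c$ has a reduction generated by two elements. Being such a pair depends only on the classes modulo $\m_z\mathfrak c$. By the Chinese remainder theorem, one pair $a_1,a_2\in\mathfrak c\cap D$ works at every $z$.

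Put $\mathfrak d=D\cap\mathfrak c\prod_z\m_z$. Then $D/\mathfrak d$ is finite over $V$, so there are $b_1,b_2\in\mathfrak d$ such that $p,b_1,b_2$ is a system of parameters. Take $x_i=pa_i+b_i$. Then $\mathfrak c$ becomes invertible on $Y'$, which gives a map $Y'\to Y/G$. This map lifts to $Y$, the normalization of $Y/G$ in $\operatorname{Frac}R$.
\end{proof}

Put $A=V[[x_1,x_2]]\subseteq D$. Take $\Lambda$, $\rho$, $e_0$ and $e_1$ from Proposition~\ref{rep}, and let $P=\hL^r$.

For a scheme $Z$ over $A_\Q$, a \emph{$\hL$-bundle} on $Z$ is an $\cO_Z\otimes_A\hL$-module that is locally a summand of a finite free module. Suppose that $Z$ is projective over $A_\Q$ with fibers of dimension $\le1$, as $Y$ and $Y'$ are. Then quasi-coherent sheaves on $Z$ have no $H^i$ for $i\ge2$. So $\Ext^i(\cE,-)=0$ for $i\ge2$ when $\cE$ is a $\hL$-bundle. Resolving two steps, we see that $\cE$ is a summand of a two-term complex of sums of sheaves $L\otimes_A\hL$, with $L$ a line bundle. Since $A_\Q$ is regular, $\RG(Z,\cE)$ is perfect over $\hL_\Q$.

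\begin{lemma}\label{nagata}
Let $C$ be a ring with a derivation $\partial$ and a central nonzerodivisor $g$ such that $\partial g=1$. If a $C/g$-module $E$ is perfect of amplitude $\le a$ over $C$, then it is perfect of amplitude $\le a-1$ over $C/g$.
\end{lemma}

\begin{proof}
Take a free resolution $(F,\phi)$ over $C$ and a homotopy $\psi$ with $\phi\psi+\psi\phi=g$. Differentiate the matrices entrywise, writing $\phi'=\partial\phi$ and $\psi'=\partial\psi$. Then
\[\phi'\phi+\phi\phi'=0,\qquad(\phi'\psi+\psi\phi')+(\phi\psi'+\psi'\phi)=1.\]
So on $\overline F=F/gF$, the maps $\phi'$ and $\psi$ are chain maps up to sign, and $\phi'\psi+\psi\phi'$ is homotopic to the identity. The homology of $\overline F$ is $E$ in degrees $0$ and $1$, and zero elsewhere. Hence $\phi'$ induces an isomorphism $H_1\to H_0$. The composite $H_1[1]\to\overline F\xrightarrow{\phi'}\overline F[1]\to H_0[1]$ is then an isomorphism. So $E[1]$ is a summand of $\overline F$, which is perfect of amplitude $\le a$ over $C/g$.
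\end{proof}

\begin{proposition}\label{bundle}
There is a $\hL$-bundle $\cE$ on $Y$ with $\RG(Y,\cE)\simeq P_\Q$ as $R\otimes_A\hL$-modules.
\end{proposition}

\begin{proof}
By \eqref{filt}, $\bigoplus_{j\ge0}(I^je_0P\oplus I^{j-1}e_1P)$ is a graded module over $\bigoplus\overline{I^jR}$. It defines a sheaf $\cB$ on $Y'$. The scheme $Y'$ is finite over the blowup $Z$ of $I$ in $\Spec A_\Q$. Since $\hL$ is flat over $A$, the direct image of $\cB$ on $Z$ is
\[(\cO_Z\otimes_Ae_0P)\oplus(\cO_Z(-1)\otimes_Ae_1P).\]
We have $\RG(Z,\cO_Z)=\RG(Z,\cO_Z(-1))=A_\Q$, so $\RG(Y',\cB)=P_\Q$. Inverting $x_1$ shows that $R$ acts through $\rho$.

Embed $Y$ in $\PP=\PP^m_{A_\Q}$, and let $L$ be the pullback of $\cO(1)$ to $Y'$. For $j\ge0$ the sheaf $\cB\otimes L^j$ is a quotient of a sum of copies of $\cB$. So it has no $H^1$, and the Leray spectral sequence gives $R^1f_*\cB=0$. Put $\cE=f_*\cB$. It has the required cohomology, and it remains to show that it is a $\hL$-bundle.

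For a vector bundle $\cV$ on $Y'$, the direct image of $\cB\otimes\cV$ on $Z$ is a $\hL$-bundle. As $Z$ is a divisor in $\PP^1_{A_\Q}$, its affine coordinate rings have flat dimension $\le1$ over $A_\Q$. The \v Cech complex then shows that the perfect complex $\RG(\cB\otimes\cV)$ has amplitude $\le1$. For $j\ge0$ there is an exact sequence of vector bundles $0\to L^{-j}\to\cO^n\to\cV\to0$. Since $\RG(\cB)$ is free, $\RG(Y,\cE(-j))=\RG(\cB\otimes L^{-j})$ is perfect of amplitude $\le0$.

By the resolution of the diagonal of $\PP$, the sheaf $\cE$ is an iterated extension of the complexes $\Omega^j_{\PP/A_\Q}(j)\otimes\RG(\cE(-j))[j]$ for $0\le j\le m$. So it is locally perfect of amplitude $\le m$ over $\cO_\PP\otimes_A\hL$.

Near a closed point, the regular scheme $Y$ is cut out in $\PP$ by part $g_1,\dots,g_m$ of a regular system of parameters. This sequence is regular on $\cO_\PP\otimes\hL$ by flatness. The residue field is finite over $V_\Q$, so the partial derivatives with respect to $x_1,x_2$ and the affine coordinates on $\PP$ span the tangent space. They extend to $\cO_\PP\otimes\hL$ by Lemma~\ref{basic}(c). Taking $\cO_\PP$-linear combinations near the point, we obtain derivations $\partial_i$ with $\partial_ig_j=\delta_{ij}$. Each $\partial_i$ descends modulo $g_1,\dots,g_{i-1}$. Applying Lemma~\ref{nagata} $m$ times shows that $\cE$ is locally finitely generated and projective over $\cO_Y\otimes\hL$.
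\end{proof}

\section{Existence in dimension three}\label{three}

We keep the notation of \S\ref{sheaves}. Replace $\cE$ by $\bigoplus_{\sigma\in G}\sigma^*\cE$, and replace $P$ by the corresponding sum of twists. We may then assume that $\sigma^*\cE\cong\cE$ for all $\sigma$. Put $\cF=\bigoplus_\sigma\sigma^*\cE$, with its natural equivariant structure.

Let $\cP$ be the thick subcategory of the derived category of equivariant $\cO_Y\otimes_A\hL$-modules generated by the sheaves $\cV\otimes_A\hL$, with $\cV$ equivariant and coherent. Call a class in $K_0(\cP)$ \emph{constant} if it is an integer combination of classes $[\cV\otimes_Ae\hL^m]$ with $e$ standard.

\begin{proposition}\label{class}
The sheaf $\cF$ lies in $\cP$, and a positive multiple of $[\cF]$ is constant.
\end{proposition}

\begin{proof}
Consider coherent sheaves $W$ on $Y\times_DY$ that are equivariant for the action of $G$ on the first factor. Put $\Phi(W)=R{\rm pr}_{1*}(W\otimes{\rm pr}_2^*\cE)$. This lies in $\cP$, because $\cE$ is a summand of a bounded complex of sums of sheaves $L\otimes\hL$.

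Let $\varphi(W)$ be the class of $\Phi(W)$ in $K_0(\cP)_\Q$ modulo constant classes. It is additive in $W$, since $\cE$ is flat over $\cO_Y$. It is unchanged when $W$ is translated by $\sigma\in G$ in the second factor, since $\sigma^*\cE\cong\cE$. Now $\cF=\Phi(W_0)$, where $W_0$ is the sum of the structure sheaves of the graphs of the elements of $G$. So it suffices to show that $\varphi=0$. We use Noetherian induction on the image of the support of $W$ in $\Spec D_\Q$. We may assume that this image is irreducible, with generic point $\eta$.

\emph{Case 1: $\eta$ is closed.} By d\'evissage, $W$ is a sheaf on $Y\times_DC$, where $C$ is a point or an integral curve in the fiber of $Y$ over $\eta$. If $C=\Spec\kappa$, then $\Phi(W)=W\otimes_\kappa\cE|_C$. Its class is constant by Lemma~\ref{standard}(b).

Let $C$ be a curve. By the case just treated, we may ignore sheaves supported over finitely many points of $C$. In particular we may replace $C$ by its normalization. Let $H$ be the group of automorphisms of $C$ induced by its stabilizer in $G$. Then $C/H$ is the normalization of an exceptional curve of $Y/G\to\Spec D_\Q$. A prime divisor centered at a closed point of a regular surface is extracted by a sequence of point blowups. Hence $C/H\cong\PP^1_\kappa$ for a finite extension $\kappa$ of $V_\Q$.

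Let $\pi:C\to\PP^1_\kappa$ be the quotient map, and use the same letter for its product with $Y$. Over a dense open subset of $C$, the sheaf $\pi^*\pi_*W$ is the sum of the $H$-translates of $W$. So $|H|\varphi(W)=\varphi(\pi^*\pi_*W)$. By the projective bundle formula, the class of $\pi_*W$ is a combination of classes $\cV\boxtimes_\kappa\cO(j)$, with $\cV$ an equivariant coherent sheaf on $Y\otimes_D\kappa$. Finally,
\[\Phi\bigl(\cV\boxtimes_\kappa\pi^*\cO(j)\bigr)=\cV\otimes_\kappa\RG\bigl(C,\cE|_C\otimes\pi^*\cO(j)\bigr).\]
The last factor is perfect over $\kappa\otimes_A\hL$. So the class is constant by Lemma~\ref{standard}(b).

\emph{Case 2: $\eta$ is not closed.} Put $\cV={\rm pr}_{1*}W$, and let $W_i=\mathcal{T}or_i^D(\cV,\cO_Y)$. These are finitely many equivariant coherent sheaves on $Y\times_DY$, supported over the closure of $\eta$. Filter the derived external product of $\cV$ and $\cE$ over $D$ by its homology sheaves $W_i\otimes{\rm pr}_2^*\cE$. The K\"unneth formula gives
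\[\sum_i(-1)^i[\Phi(W_i)]=[\cV\otimes^L_D\RG(Y,\cE)]=[\cV\otimes_D^LP].\]
This class is constant by Lemma~\ref{standard}(a).

Over the local ring $D_\eta$, the scheme $Y$ is the spectrum of the semilocal principal ideal domain $R_\eta$, which is flat over $D_\eta$. So $(W_i)_\eta=0$ for $i>0$, and
\[(W_0')_\eta=W_\eta\otimes_{R_\eta}(R_\eta\otimes_{D_\eta}R_\eta),\qquad\text{where }W_0'=\mathcal{T}or_0^D(\cV,\cO_Y).\]
The bimodule $R_\eta\otimes_{D_\eta}R_\eta$ embeds in $\prod_GR_\eta$. This gives it a filtration whose factors are nonzero ideals of the individual graphs, and each such ideal is free of rank one. Hence $(W_0')_\eta$ has a filtration whose factors are the $|G|$ translates of $W_\eta$.

By the localization sequence, the alternating sum of the $\mathcal{T}or_i$ differs from the sum of the translates of $W$ by classes supported over proper closed subsets of $\overline{\{\eta\}}$. By induction, $|G|\varphi(W)=0$.
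\end{proof}

\begin{lemma}\label{tilting}
There is an equivariant vector bundle $\cT$ on $Y$ that generates the bounded derived category of equivariant coherent sheaves as a thick subcategory, and satisfies $\Ext^i_G(\cT,\cT)=0$ for all $i>0$.
\end{lemma}

\begin{proof}
The normal surface $Y/G$ is projective and birational over a regular surface. Hence $H^1(Y,\cO_Y)^G=H^1(Y/G,\cO)=0$. So $\Ext_G^1(L,L)=0$ for every equivariant line bundle $L$.

Write $\cS=\{L_0,\dots,L_c\}$, and let $s_0,\dots,s_m$ be invariant sections generating $\cN$. For $l\gg0$, list the bundles
\[L_a\otimes\cN^{\,l(a(m+1)+i)}\qquad(0\le a\le c,\ 0\le i\le m)\]
as $E_1,\dots,E_n$, in order of increasing exponent. By Serre vanishing, $\Ext^1_G(E_a,E_b)=0$ for $a\le b$. By the Koszul complex on $s_0^l,\dots,s_m^l$, the thick subcategory they generate contains $L_a\otimes\cN^{lj}$ for all $a$ and all $j\in\mathbb Z$. By Discussion~\ref{resolution} and the regularity of $Y$, it is the whole category.

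Start with $T=E_b$. For $a=b+1,\dots,n$ in turn, replace $T$ by the extension of a sum of copies of $E_a$ by $T$ given by a finite set of generators of $\Ext^1_G(E_a,T)$. This kills $\Ext^1_G(E_a,T)$ and preserves the vanishing of $\Ext^1_G(E_{a'},T)$ for $a'<a$. The final bundle $T_b$ has $\Ext^1_G(E_a,T_b)=0$ for all $a$. Take $\cT=\bigoplus T_b$. The groups $\Ext^i_G$ between vector bundles vanish for $i\geq2$ in any case.
\end{proof}

\begin{theorem}\label{main}
Every complete local domain of mixed characteristic and dimension at most three with F-finite residue field has a lim Cohen-Macaulay sequence.
\end{theorem}

\begin{proof}
We may assume that the dimension is three. By Cohen's structure theorem and restriction of scalars, we may assume that the ring is a Galois extension $R$ of $D=V[[u,w]]$. By Theorem~\ref{weakstrong}, it suffices to verify the hypothesis of Proposition~\ref{criterion}.

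The sheaf $\cF$ is a quotient of some $\cV\otimes\hL$, and $H^2$ vanishes on $Y$. So after twisting $\cT$ by a negative power of $\cN$, we may assume that $\Ext^1_G(\cT,\cF)=0$. Put $\Xi=\operatorname{End}_G(\cT)$. Since $\hL$ is flat over $A$, the functor $R\Hom_G(\cT,-)$ is an equivalence from $\cP$ to the perfect complexes over $\Xi\otimes_A\hL$. Its inverse is $\cT\otimes^L_\Xi-$. It takes constant classes into the image of $K_0(\Xi\otimes_A\Lambda)$.

By Proposition~\ref{class}, for some $c\geq1$ the class of the module $N=\Hom_G(\cT,\cF^c)$ lies in this image. The module $N$ is perfect. Since $\cF$ is a $\hL$-bundle,
\[\Ext^i(N,\Xi\otimes\hL)=\Ext^i_G(\cF^c,\cT\otimes\hL)=0\qquad(i\ge2).\]
So there is a resolution $0\to N_1\to N_0\to N\to0$ with $N_0$ finite free and $N_1$ finitely generated projective. The class $[N_1]$ also comes from $K_0(\Xi\otimes\Lambda)$. Hence, after adding to both terms the reduction of one projective $\Xi\otimes\Lambda$-module, we may assume that $N_0$ and $N_1$ are the reductions of finitely generated projective $\Xi\otimes\Lambda$-modules $Q_0$ and $Q_1$. The map $N_1\to N_0$ lifts to $Q_1\to Q_0$, by projectivity. Put
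\[M=\RG\bigl(Y,\ [\cT\otimes_\Xi Q_1\to\cT\otimes_\Xi Q_0]\bigr).\]
This is a complex of $R\otimes_A\Lambda_\Q$-modules. It is perfect over $\Lambda_\Q$, because $\RG(Y,\cT)$ is perfect over $A_\Q$ and $\Lambda$ is flat over $A$. Its derived reduction to $\hL_\Q$ is $\RG(Y,\cF^c)$. This is a finite direct sum of $G$-twists of $P_\Q$, so Proposition~\ref{criterion} applies.
\end{proof}

\section{Rings with regular generic fiber}\label{generic}

In this section $d$ is arbitrary, and we do not use Lemma~\ref{basic}(d). In place of Proposition~\ref{class} we use Weibel's homotopy $K$-theory $KH$.

\begin{lemma}\label{KH}
\begin{enumerate}
\item[(a)] If $p$ lies in the Jacobson radical of a ring $C$, then the kernel of $K_0(C[1/p])\to KH_0(C[1/p])$ is torsion.
\item[(b)] Let $q:\wt X\to X$ be a finite surjection of Noetherian schemes of finite dimension. Let a finite group $G$ act on $\wt X$ over $X$, transitively on the geometric fibers. Then for every closed $Z\subseteq X$,
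\[KH_0(X\text{ on }Z)_\Q\cong KH_0(\wt X\text{ on }q^{-1}Z)_\Q^G.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For every ring $C$ one has $NK_*(C)[1/p]\cong NK_*(C[1/p])$ \cite{Wei81}. Hence the fiber $F$ of $K\to KH$ satisfies $F(C)[1/p]\simeq F(C[1/p])$ and $F(C/p)[1/p]\simeq0$. So a multiple of any element of the kernel comes from a class in $K_0(C)$ that becomes torsion in $K_0(C/p)$. But $K_0(C)\to K_0(C/p)$ is injective.

(b) The theory $KH$ is represented by the motivic spectrum $KGL$, compatibly with pullback \cite{Cis13}. The spectrum $KGL_\Q$ is a Beilinson motive. Beilinson motives satisfy proper base change and the projection formula, and isomorphisms between them can be tested at points, after finite field extensions \cite[\S\S4.3, 14.2, 14.3]{CD19}. So $\mathbf 1\to(q_*\mathbf 1)^G$ is an isomorphism: this is clear when the reduced fiber is a set of rational points permuted transitively. Tensor with $KGL_\Q$ and take sections over $X$ and over $X\setminus Z$.
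\end{proof}

\begin{theorem}\label{regular}
Let $R$ be a complete local domain of mixed characteristic, of any dimension, with F-finite residue field. If $R[1/p]$ is regular, then $R$ has a weakly lim Cohen-Macaulay sequence.
\end{theorem}

\begin{proof}
Choose a Noether-Cohen normalization $A\subseteq R$, and a Galois extension $\wt R\supseteq R$ of $A$ with group $G$. Apply Proposition~\ref{rep} to $\wt R$, and let $P=\hL^r$. For each $A$-embedding $\sigma:R\to\wt R$, let $P_\sigma$ be $P$ with $R$ acting through $\sigma$. Put $P'=\bigoplus_\sigma(P_\sigma)_\Q$ and $C=R\otimes_A\hL_\Q$. Note that $R_\Q$ is a projective $A_\Q$-module.

\emph{Step 1: a relation in $KH_0$.} Let $T=R[[\xi_1,\dots,\xi_{d-1}]]$, made into a flat $A$-algebra by $x_i\mapsto x_i+\xi_i$. Thus $T=R\widehat\otimes_VA$. Put $\wt T=T\otimes_A\wt R$. Let $\mathcal C$ be the category of perfect complexes over $\wt T_\Q$ supported on $V(\xi)$. It is generated as a thick subcategory by the Koszul complex on $\xi$, which resolves $(R\otimes_A\wt R)_\Q$.

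The graph $W_\sigma=\wt R_\Q$ of $\sigma$ lies in $\mathcal C$. Indeed, $W_\sigma$ and $\wt T_\Q$ are flat over $\wt R_\Q$. The fiber of $\wt T_\Q$ over a closed point with residue field $\kappa$ is the regular ring $R\otimes_V\kappa$. So $W_\sigma$ has finite projective dimension.

The class $w=\sum_\sigma[W_\sigma]$ is $G$-invariant. The ring $T_\Q$ is regular, so $KH_0(T_\Q\text{ on }V(\xi))=K_0(R_\Q)$. By Lemma~\ref{KH}(b), a positive multiple of $w$ is equal in $KH_0(\mathcal C)$ to an integer combination of classes $[E\otimes_A\wt R]$, with $E$ a finitely generated projective $R_\Q$-module.

\emph{Step 2: transport to $C$.} For $W\in\mathcal C$, the complex $W\otimes^L_{\wt R}P$ is a complex over $T\otimes_A\hL_\Q$ with $\xi$-power torsion homology. The central sequence $\xi$ is Koszul-regular in this ring, with quotient $C$, because $T_\Q$ and $R_\Q$ are flat over $A_\Q$. So the complex is naturally a complex over the $\xi$-adic completion. By Lemma~\ref{basic}(c) and Taylor's formula,
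\[a\otimes\lambda\longmapsto\sum_\alpha\frac{a(-\xi)^\alpha}{\alpha!}\otimes\partial^\alpha\lambda\]
is a ring map from $C$ to this completion. It is a section of reduction modulo $\xi$. Restricting scalars along it gives an exact functor $\Phi$ from $\mathcal C$ to the derived category of $C$. We have
\[\Phi(W_\sigma)=(P_\sigma)_\Q,\qquad\Phi(E\otimes_A\wt R)=E\otimes_A\hL^r.\]
The generator of $\mathcal C$ goes to a free module, so $\Phi$ takes values in perfect complexes. Apply $\Phi$ to the relation from Step 1, and then apply Lemma~\ref{KH}(a) to $R\otimes_A\hL$. We find that $P'$ is perfect over $C$, and that a positive multiple $c[P']$ lies in the image of $K_0(R\otimes_A\Lambda_\Q)$.

\emph{Step 3: lifting.} The $R_\Q$-module $\omega_R=\Hom_A(R,A)_\Q$ is invertible, since $R_\Q$ is regular. For $i>0$, adjunction gives
\[\Ext^i_C(P',\omega_R\otimes_A\hL)=\Ext^i_{\hL_\Q}(P',\hL_\Q)=0.\]
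So $\Ext^i_C(P',C)=0$ for $i>0$, and the perfect module $P'$ is projective. By Step 2 there are finitely generated projective $R\otimes_A\Lambda_\Q$-modules $Q_0,Q_1$ whose reductions satisfy ${P'}^c\oplus\overline Q_1\cong\overline Q_0$. Lift the inclusion $\overline Q_1\to\overline Q_0$ to a map $Q_1\to Q_0$. This two-term complex is perfect over $\Lambda_\Q$ and reduces to ${P'}^c$. Proposition~\ref{criterion} completes the proof.
\end{proof}

\end{document}
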